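\documentclass[12pt]{amsart}

\usepackage{amsthm,amsmath,amssymb}

\newcommand{\Coll}{\mathrm{Coll}}
\newcommand{\Add}{\mathrm{Add}}
\newcommand{\lev}{\mathrm{Lev}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\force}{\Vdash}
\newcommand{\restr}{\upharpoonright}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{coroll}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\begin{document}

\title[The Super Tree Property at All Successors of Singulars]{The Super Tree Property at All Successors of Singular Cardinals}
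\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
From a proper class of supercompact cardinals we build a model of GCH in which the successor of every singular cardinal has the super tree property. In a second model, the super tree property holds at every regular cardinal above $\aleph_1$ except the double successors of singular cardinals. In a third, the usual tree property holds at every regular cardinal above $\aleph_1$ except the double successors of the fixed points of the aleph function.
\end{abstract}

\maketitle

\section{Introduction}

A regular cardinal $\kappa$ has the tree property if there is no $\kappa$-Aronszajn tree, that is, no tree of height $\kappa$ whose levels and branches all have size less than $\kappa$. The strong tree property and the super tree property (also called ITP) are successive strengthenings in which the levels are indexed by $[\lambda]^{<\kappa}$; see \S\ref{sec:def}. Among inaccessible cardinals, these three properties single out the weakly compact, the strongly compact \cite{Jech} and the supercompact ones \cite{Mag74}. All three can also hold at small cardinals \cite{Mitchell,Weiss}.

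Magidor asked whether all regular cardinals above $\aleph_1$ can have the tree property at once, and the same has been asked about the two stronger properties. The basic constraint is Specker's theorem \cite{Specker}: if $\mu^{<\mu}=\mu$, then the tree property fails at $\mu^+$. Each of the following is known to be consistent relative to large cardinals.

\begin{enumerate}
\item (Magidor and Shelah \cite{MS}, Sinapova \cite{Sinapova}) The tree property holds at $\aleph_{\omega+1}$.
\item (Cummings and Foreman \cite{CF}) The tree property holds at every $\aleph_n$ with $n\geq 2$. Their model satisfies the super tree property at these cardinals (Fontanella \cite{Font13}, Unger \cite{Unger14}).
\item (Neeman \cite{Neeman}) The tree property holds at every regular cardinal in $[\aleph_2,\aleph_{\omega+1}]$.
\item (Fontanella \cite{Font14}) The strong tree property holds at $\aleph_{\omega+1}$.
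\item (Hachtman and Sinapova \cite{HS}) The super tree property holds at $\aleph_{\omega+1}$.
\item (Adkisson \cite{Adk24}) The super tree property holds at every $\aleph_n$ with $n\geq2$, and the strong tree property holds at $\aleph_{\omega+1}$. Alternatively, the super tree property holds at every regular cardinal in $[\aleph_4,\aleph_{\omega+1}]$.
\item (Adkisson \cite{Adk26}, extending Golshani and Hayut \cite{GH}) For a given countable ordinal $\theta$, the first $\theta$ successors of singular cardinals have the super tree property. For the strong tree property there are also results on certain sets of singular cardinals of different cofinalities \cite{Adk25,Adk26}.
\item (Cummings, Hayut, Magidor, Neeman, Sinapova and Unger \cite{Six}) The tree property holds at every regular cardinal in $[\aleph_2,\aleph_{\omega^2+3}]$, and $\aleph_{\omega^2}$ is a strong limit.
\end{enumerate}

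To our knowledge, it was open whether even the usual tree property can hold at all successors of singular cardinals below $\aleph_{\omega_1}$. We extend Fontanella's theorem, and its improvements (5) and (7), to all singular cardinals. In the next three theorems we assume the consistency of ZFC with a proper class of supercompact cardinals.

\medskip

\noindent{\bf Theorem A.} There is a model of ZFC and GCH in which the successor of every singular cardinal has the super tree property.

\medskip

\noindent By Specker's theorem, no other successor cardinal can have the tree property under GCH. If we keep GCH only at singular cardinals, we again reach every cardinal that Specker's theorem allows.

\medskip

\noindent{\bf Theorem B.} There is a model of ZFC in which $2^\nu=\nu^+$ for every singular $\nu$, and the super tree property holds at every regular cardinal above $\aleph_1$ that is not the double successor of a singular cardinal.

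\medskip

\noindent For the usual tree property we can remove most of the remaining exceptions.

\medskip

\noindent{\bf Theorem C.} There is a model of ZFC in which the successor of every singular cardinal has the super tree property, and the tree property holds at every regular cardinal above $\aleph_1$ that is not of the form $\nu^{++}$ with $\nu=\aleph_\nu$.

\medskip

\noindent In particular the tree property can hold at all regular cardinals from $\aleph_2$ to the successor of the first fixed point of the aleph function. This interval is much longer than the one in (8). Unlike that one, it does not contain the double successor of a strong limit cardinal.

Since \cite{MS}, branches at the successor of a singular cardinal $\nu$ have been found in two steps. One first shrinks the levels to a fixed size below $\nu$, and then finds a branch through the resulting narrow system. The second step is known to work globally \cite{LH}; the difficulty lies in the first (see the discussion in \cite{AdkNote}). Neeman's method, used in (3)--(7), performs the first step by collapsing an auxiliary singular cardinal whose choice depends on $\nu$. We show that no auxiliary cardinal is needed. A generic elementary embedding induces an ultrafilter on each level of the tree. If the embedding comes from a sufficiently closed forcing, then a single condition forces all these ultrafilters to contain prescribed small sets (Theorem \ref{narrow}). The proof applies to ultrafilters the splitting argument that Magidor and Shelah \cite{MS} applied to branches.

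The passage from small levels to an ineffable branch in \S\ref{sec:sing} adapts the argument of \cite{HS}. The forcing of \S\ref{sec:forcing} is a class length variant of the constructions of Mitchell \cite{Mitchell}, Abraham \cite{Abraham}, and Cummings and Foreman \cite{CF}. The idea of treating $\nu^{++}$ by adding many subsets to a cardinal below $\nu$, which we use for Theorem C, appears in Unger \cite{Unger16}.

\section{Preliminaries and Notation}

We write $p\leq q$ when $p$ is the stronger condition. A forcing is \emph{$\rho$-closed} if decreasing sequences of length less than $\rho$ have lower bounds, and \emph{$\rho$-directed closed} if directed sets of size less than $\rho$ do. When we speak of the sequences added by a forcing, we mean sequences of ground model objects. A forcing has the \emph{$\rho$-covering property} if the range of each such sequence of length less than $\rho$ is included in a ground model set of size less than $\rho$. For regular $\rho$, this follows from the $\rho$-c.c.\ and implies that $\rho$ stays regular.

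The forcings $\Coll(\rho,\theta)$ and $\Add(\rho,J)$ consist of the partial functions of size less than $\rho$ from $\rho$ to $\theta$ and from $J\times\rho$ to $2$ respectively, ordered by reverse inclusion. We write $j[X]$ for the pointwise image of $X$. The following standard facts can be found in \cite{Cummings}.

\begin{lemma}[Easton]\label{easton}
Let $\rho$ be regular and uncountable, let $\bK$ be $\rho$-c.c.\ and $\bE$ be $\rho$-closed, and let $K\times E$ be generic. Then $\bK$ is $\rho$-c.c.\ in $V[E]$, and every sequence of length less than $\rho$ in $V[K\times E]$ lies in $V[K]$.
\end{lemma}

\begin{lemma}[Absorption]\label{absorb}
Let $\rho$ be regular and $\rho<\theta=\theta^{<\rho}$. If $\bT$ is $\rho$-closed and $|\bT|\leq\theta$, then $\bT\times\Coll(\rho,\theta)$ and $\Coll(\rho,\theta)$ have isomorphic dense subsets.
\end{lemma}

\begin{lemma}[Term forcing]\label{term}
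Let $\dot\bQ$ be an $\bR$-name for a $\rho$-closed forcing. Order the names for its conditions by letting $\dot q_1\leq\dot q_0$ when this is forced by every condition. The resulting forcing is $\rho$-closed, and its product with $\bR$ projects onto $\bR*\dot\bQ$.
\end{lemma}

\begin{lemma}[Laver]\label{laver}
For every supercompact $\kappa$ there is $\ell:\kappa\to\kappa$ with $\ell(\xi)\geq\xi$ for all $\xi$ and with the following property. For each cardinal $\theta\geq\kappa$ there is $j:V\to M$ with critical point $\kappa$ such that ${}^\theta M\subseteq M$ and $j(\ell)(\kappa)=\theta<j(\kappa)$.
\end{lemma}

We also use two familiar facts about embeddings. An embedding $j:V\to M$ lifts to $V[G]\to M[H]$ whenever $H$ is generic over $M$ and $j[G]\subseteq H$. If ${}^\theta M\subseteq M$ and $G$ is generic for a $\theta^+$-c.c.\ forcing that belongs to $M$, then $M[G]$ is closed under $\theta$-sequences in $V[G]$.

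\section{The Strong and the Super Tree Properties}\label{sec:def}

We follow the terminology of \cite{Font14}. Let $\kappa>\aleph_1$ be regular and let $\lambda\geq\kappa$.

\begin{definition}
A \emph{$(\kappa,\lambda)$-tree} is a family $F$ of functions $f:X\to2$, with $X\in[\lambda]^{<\kappa}$, which is closed under restrictions and whose levels $\lev_X=\{f\in F;\ \dom(f)=X\}$ satisfy $0<|\lev_X|<\kappa$ for all $X\in[\lambda]^{<\kappa}$.
\begin{enumerate}
\item A \emph{cofinal branch} is a function $b:\lambda\to 2$ all of whose restrictions to sets in $[\lambda]^{<\kappa}$ are in $F$.
\item A \emph{level sequence} is a function $D$ that picks $D(X)\in\lev_X$ for each $X$.
\item A cofinal branch $b$ is \emph{ineffable} for $D$ if $b\restr X=D(X)$ for stationarily many $X$.
\end{enumerate}
\end{definition}

\begin{definition}
The cardinal $\kappa$ has the \emph{strong tree property} if for all $\lambda\geq\kappa$ every $(\kappa,\lambda)$-tree has a cofinal branch. The principle \emph{$(\kappa,\lambda)$-ITP} says that every level sequence of every $(\kappa,\lambda)$-tree has an ineffable branch. If it holds for all $\lambda\geq\kappa$, then $\kappa$ has the \emph{super tree property}.
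\end{definition}

Recall that a club of $[\lambda]^{<\kappa}$ is closed under unions of directed families of size less than $\kappa$. At successors of regular cardinals we will need two branch lemmas of Unger \cite{Unger12,Unger13,Unger14}, which we prove in the form required.

\begin{lemma}\label{square}
If $\bK\times\bK$ is $\kappa$-c.c., then $\bK$ adds no new cofinal branch to a $(\kappa,\lambda)$-tree.
\end{lemma}

\begin{proof}
Suppose that $k$ forces $\dot b$ to be a new cofinal branch. By recursion on $i<\kappa$, take an extension of $k$ that decides $\dot b\restr\{\xi_h;\ h<i\}$. It leaves some $\dot b(\xi_i)$ undecided, so it has extensions $k_i^0,k_i^1$ with $k_i^n\force\dot b(\xi_i)=n$. The pairs $(k_i^0,k_i^1)$ form an antichain of size $\kappa$.
\end{proof}

\begin{lemma}\label{ccclosed}
In a model $N$, let $\rho<\kappa$ be regular and uncountable, with $2^\sigma\geq\kappa$ for some $\sigma<\rho$. Let $\bK$ be $\rho$-c.c., let $\bE$ be $\rho$-closed, and let $K\times E$ be generic. Let $b:\lambda\to2$ be in $N[K\times E]$. Suppose that $N[K]$ contains a sequence $\langle L_X;\ X\in([\lambda]^{<\kappa})^N\rangle$ of sets of size less than $\kappa$ with $b\restr X\in L_X$ for all $X$. Then $b\in N[K]$.
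\end{lemma}

\begin{proof}
Suppose not. Working below a condition of $K\times E$, we may assume that the hypotheses and $\dot b\notin N[\dot K]$ are forced.

Given $k\in\bK$ and $e^0,e^1\in\bE$, we can extend all three so that $(k,e^0)$ and $(k,e^1)$ force different values for some $\dot b(\xi)$. Indeed, in an extension by $\bK$ below $k$, the condition $e^0$ leaves some $\dot b(\xi)$ undecided; extend $e^1$ to decide it, and $e^0$ to decide it the other way. We repeat this step, each time starting from a $k$ incompatible with those already obtained, and taking lower bounds in $\bE$ at limit stages. After fewer than $\rho$ steps we have a maximal antichain of $\bK$. Thus every $e\in\bE$ has extensions $e^0,e^1$, with a set $x\in[\lambda]^{<\rho}$, such that in $N[K]$ they force different values for $\dot b(\xi)$ for some $\xi\in x$.

Take $\sigma$ minimal. In $N$, build a tree of conditions $\langle e_s;\ s\in{}^{\leq\sigma}2\rangle$ in which $e_{s^\frown0}$, $e_{s^\frown 1}$ and $x_s$ are obtained from $e_s$ in this way. The union $X$ of the sets $x_s$, for $s\in{}^{<\sigma}2$, has size less than $\kappa$. In $N[K]$, extend each $e_s$ with $s\in({}^\sigma2)^N$ to decide $\dot b\restr X$. The values are pairwise distinct, so $|L_X|\geq\kappa$, a contradiction.
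\end{proof}

\section{Branches of Ultrafilters}\label{sec:narrow}

In this section and the next, $W$ is a model of ZFC in which $\nu$ is a singular cardinal of cofinality $\tau$. We fix $\lambda\geq\nu^+$ and put $P=([\lambda]^{<\nu^+})^W$. We let $F\in W$ be a $(\nu^+,\lambda)$-tree. Sizes of members of $W$ are computed in $W$. No assumption is made on cardinal arithmetic.

\begin{definition}
A forcing in $W$ is \emph{admissible} if it has the form $\bK\times\bE$, where
\begin{enumerate}
\item $\bK$ is $\kappa$-c.c.\ for some regular $\kappa<\nu$ and adds no sequences of length $\tau$;
\item $\bE$ is $\tau^+$-closed.
\end{enumerate}
\end{definition}

Note that $\bE$ is still $\tau^+$-closed after forcing with $\bK$, so an admissible forcing adds no sequences of length $\tau$.

A \emph{$W$-ultrafilter} on a set $L\in W$ is an ultrafilter of the algebra $\mathcal P(L)\cap W$; it need not belong to $W$. We call it \emph{$\rho$-complete} if it contains the intersection of each of its subfamilies that lies in $W$ and has size less than $\rho$.

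\begin{definition}
A \emph{branch of ultrafilters} through $F$ is a sequence $\langle U_X;\ X\in P\rangle$, in a generic extension of $W$, such that
\begin{enumerate}
\item $U_X$ is a $\tau^+$-complete $W$-ultrafilter on $\lev_X$;
\item if $X\subseteq Y$ and $A\subseteq\lev_X$ is in $W$, then $A\in U_X$ if and only if $\{f\in\lev_Y;\ f\restr X\in A\}\in U_Y$.
\end{enumerate}
\end{definition}

Condition (2) implies that
\begin{equation}\label{down}
X\subseteq Y\text{ and }A\in U_Y\ \Longrightarrow\ \{f\restr X;\ f\in A\}\in U_X.
\end{equation}

\begin{theorem}[Narrowing Theorem]\label{narrow}
Suppose that a condition $p$ in an admissible forcing forces $\langle\dot U_X;\ X\in P\rangle$ to be a branch of ultrafilters through $F$. Then there are $q\leq p$, an infinite cardinal $\mu<\nu$ and a sequence $\langle A_X;\ X\in P\rangle\in W$ such that, for every $X$, we have $|A_X|\leq\mu$ and $q\force A_X\in\dot U_X$.
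\end{theorem}

\begin{proof}
Let the forcing be $\bK\times\bE$, with $\bK$ being $\kappa$-c.c., and let $p=(k_0,e_0)$. Take a generic $K\subseteq\bK$ containing $k_0$. We work in $W[K]$ and regard the $\dot U_X$ as $\bE$-names. By the chain condition, $\nu$ and $\nu^+$ are still cardinals, and any $\nu$ members of $P$ are included in a single member of $P$.

\begin{claim}\label{c1}
There are $e_1\leq e_0$ and $\mu_0<\nu$ such that $e_1$ forces every $\dot U_X$ to have a member of size at most $\mu_0$.
\end{claim}

\begin{proof}
Let $\langle\nu_i;\ i<\tau\rangle\in W$ be a sequence of cardinals cofinal in $\nu$, and force with $\bE$ below $e_0$. Suppose that for every $i$ there is $X_i$ such that $U_{X_i}$ has no member of size at most $\nu_i$. The sequence of the $X_i$ is in $W$, so its union $Y$ is in $P$. In $W$, the level $\lev_Y$ is a union of $\tau$ sets of size less than $\nu$. By completeness one of them is in $U_Y$. It has size at most $\nu_i$ for some $i$, and then \eqref{down} contradicts the choice of $X_i$. So some $\nu_i$ works for all $X$, and some $e_1\leq e_0$ forces this.
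\end{proof}

For $e\leq e_1$ and $X\in P$, let $m(e,X)$ be the least size of a set $A\in W$ such that $e\force A\in\dot U_X$. We have $m(e,X)\leq\nu$, and $X\subseteq Y$ implies $m(e,X)\leq m(e,Y)$ by \eqref{down}. For fixed $e$ there are at most $\nu$ values. Hence there is a largest value $m(e)$, and there is $X(e)\in P$ such that $m(e,X)=m(e)$ for all $X\supseteq X(e)$.

\begin{claim}\label{c2}
If $e\leq e_1$ and $m(e,X)=\nu$, then there are conditions $e^\xi\leq e$ and pairwise disjoint sets $A^\xi\in W$, for $\xi<\nu$, such that $e^\xi\force A^\xi\in\dot U_X$.
\end{claim}

\begin{proof}
We choose them recursively, with $|A^\xi|\leq\mu_0$. At stage $\xi$, the chain condition gives a set $C\subseteq\lev_X$ in $W$, of size less than $\nu$, which includes all the earlier sets. Since $m(e,X)=\nu$, some extension of $e$ forces $C\notin\dot U_X$. By Claim \ref{c1}, a further extension $e^\xi$ forces $A\in\dot U_X$ for a particular $A$ of size at most $\mu_0$. Put $A^\xi=A\setminus C$.
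\end{proof}

\begin{claim}\label{c3}
There is $e\leq e_1$ with $m(e)<\nu$.
\end{claim}

\begin{proof}
Suppose not. Let $\sigma$ be the least cardinal with $\nu^\sigma>\nu$, so that $\omega\leq\sigma\leq\tau$. We build conditions $e_s$ for $s\in{}^{\leq\sigma}\nu$, decreasing along each branch. We start with $e_\emptyset=e_1$ and take lower bounds at limit lengths. Suppose that $i<\sigma$ and that $e_s$ is defined for all $s\in{}^i\nu$. There are at most $\nu$ such $s$, so some $X_i\in P$ includes all the sets $X(e_s)$. For each $s\in{}^i\nu$, Claim \ref{c2} gives conditions $e_{s^\frown\xi}\leq e_s$ and pairwise disjoint sets $A_{s^\frown\xi}\subseteq\lev_{X_i}$, for $\xi<\nu$, such that
\[
e_{s^\frown\xi}\force A_{s^\frown\xi}\in\dot U_{X_i}.
\]
Since $\bK$ adds no sequences of length $\sigma$, the set $Y=\bigcup_{i<\sigma}X_i$ is in $P$. For the same reason, for each $s\in{}^\sigma\nu$ the sequence of sets
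\[
\{f\in\lev_Y;\ f\restr X_i\in A_{s\restr(i+1)}\}\qquad(i<\sigma)
\]
is in $W$. The condition $e_s$ forces all these sets into $\dot U_Y$, so they have a common element $f_s$. If $s$ and $t$ first differ at $i$, then $f_s\restr X_i$ and $f_t\restr X_i$ lie in disjoint sets. Hence $\lev_Y$ has at least $\nu^\sigma>\nu$ elements, a contradiction.
\end{proof}

Fix such an $e$ and an infinite $\mu_1$ with $m(e)\leq\mu_1<\nu$. Take $k\leq k_0$ in $K$ forcing that $m(e,X)\leq\mu_1$ for all $X$. We return to $W$. For each $X$, choose a maximal antichain of conditions $k'\leq k$, each with a set $A$ of size at most $\mu_1$ such that $(k',e)\force A\in\dot U_X$. Let $A_X$ be the union of these sets. Then $q=(k,e)$ and $\mu=\max(\mu_1,\kappa)$ are as required.
\end{proof}

For principal ultrafilters, the theorem yields a version of the branch lemma of \cite{MS}; compare \cite[Lemma 2.20]{Adk24}.

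\begin{coroll}\label{nobranch}
An admissible forcing adds no new cofinal branch to $F$.
\end{coroll}

\begin{proof}
Suppose that $p$ forces $\dot b$ to be a new cofinal branch. Apply Theorem \ref{narrow} to the principal ultrafilters at the nodes $\dot b\restr X$. We get $q\leq p$ and $\mu<\nu$ such that, for every $X$, the set $A_X$ of possible values of $\dot b\restr X$ below $q$ has size at most $\mu$.

We conclude with a classical argument of Kurepa. Every member of $A_X$ has an extension in $A_Y$ for all $Y\supseteq X$. Since $\dot b$ is new, it has two such extensions when $Y$ is large enough. So there is an increasing sequence $\langle X_i;\ i<\mu^+\rangle$ in $P$ such that every member of $A_{X_i}$ has two extensions in $A_{X_{i+1}}$. Let $Y$ be its union and fix $g\in A_Y$. For each $i$, choose $g_i\in A_Y$ that agrees with $g$ on $X_i$ but not on $X_{i+1}$. These are $\mu^+$ distinct members of $A_Y$, a contradiction.
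\end{proof}

\section{The Super Tree Property at Successors of Singular Cardinals}\label{sec:sing}

We now give a sufficient condition for $(\nu^+,\lambda)$-ITP in $W$.

\begin{definition}
A \emph{$\rho$-measure} is a $\rho$-complete $W$-ultrafilter $U$ on $P$ such that
\begin{enumerate}
\item $U$ contains every club of $P$ that lies in $W$;
\item if $h\in W$ and $h(Z)\in Z$ for $U$-almost all $Z$, then there is $X\in P$ such that $h(Z)\in X$ for $U$-almost all $Z$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{seed}
Suppose that in a generic extension of $W$ there is an elementary embedding $j:W\to M$ with critical point at least $\rho$, and that $j[\theta]\in M$ for some $\theta$ with $|P|\leq\theta<j(\nu)$. Then this extension contains a $\rho$-measure.
\end{lemma}

\begin{proof}
If $g\in W$ maps $\theta$ onto $P$, then $j(g)$ maps $j[\theta]$ onto $j[P]$. So $j[P]$ is in $M$ and has size less than $j(\nu)$ there. Hence $Z^*=\bigcup j[P]$ belongs to $j(P)$. Let $U$ consist of the sets $S\subseteq P$ in $W$ with $Z^*\in j(S)$. This is a $\rho$-complete $W$-ultrafilter. If $C\in W$ is a club, then $j[C]=j[P]\cap j(C)$ is a directed family in $M$ with union $Z^*$, so $Z^*\in j(C)$. Finally, if $j(h)(Z^*)\in Z^*$, then $j(h)(Z^*)\in j(X)$ for some $X\in P$.
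\end{proof}

\begin{theorem}\label{criterion}
Suppose that for unboundedly many regular $\rho<\nu$ there is an admissible forcing with the $\rho$-covering property which forces that a $\rho$-measure exists. Then $(\nu^+,\lambda)$-ITP holds in $W$.
\end{theorem}

\begin{proof}
Let $D\in W$ be a level sequence of $F$. Take an admissible forcing with a name $\dot U$ for a $\tau^+$-measure. For $X\in P$, let $\dot U_X$ name the family of all $A\subseteq\lev_X$ in $W$ such that
\[
\{Z\supseteq X;\ D(Z)\restr X\in A\}\in\dot U.
\]
This is forced to be a branch of ultrafilters. Fix $q$, $\mu$ and $\langle A_X;\ X\in P\rangle$ as in Theorem \ref{narrow}.

\begin{claim}\label{few}
In $W$ there are a set $B$ of fewer than $\nu$ cofinal branches and a set $X^*\in P$ with the following property. For every $X\supseteq X^*$ there is $Y\supseteq X$ such that, whenever $f\in A_Y$ and $f\restr X\in A_X$, we have $f\restr X=b\restr X$ for some $b\in B$.
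\end{claim}

\begin{proof}
In $W$, enumerate each $A_Y$ as $\{f_\xi^Y;\ \xi<\mu\}$, allowing repetitions. Choose $\rho>\mu$ as in the hypothesis, and pass to a corresponding extension of $W$ with a $\rho$-measure $U'$. Say that $\xi$ \emph{converges at} $X$ if the map $Y\mapsto f_\xi^Y\restr X$ is constant on a set in $U'$. Convergence at $X$ implies convergence at all subsets of $X$ in $P$.

If $\xi$ converges at every $X$, then the constant values are the restrictions of a cofinal branch $b_\xi$, and $b_\xi\in W$ by Corollary \ref{nobranch}. For any other $\xi$, choose $X_\xi$ at which $\xi$ does not converge. By the covering property, there is a set $B\in W$ of fewer than $\rho$ cofinal branches which contains every $b_\xi$, and there is $X^*\in P$ which includes every $X_\xi$.

Fix $X\supseteq X^*$. Suppose that $\xi<\mu$ and that $g\in A_X$ is not the restriction of a member of $B$. Then
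\[
\{Y\supseteq X;\ f_\xi^Y\restr X\neq g\}\in U'.
\]
Otherwise $\xi$ would converge at $X$, hence everywhere by the choice of $X^*$, and we would have $g=b_\xi\restr X$. The displayed sets form a family in $W$ of size at most $\mu$. Any $Y\supseteq X$ that belongs to all of them is as required.
\end{proof}

Enlarge $X^*$ so that distinct members of $B$ differ on $X^*$. Let $U$ be the interpretation of $\dot U$ by a generic filter containing $q$. For $X\supseteq X^*$ put
\[
S_X=\{Z\supseteq X;\ D(Z)\restr X=b\restr X\text{ for some }b\in B\}.
\]
If $Y$ is given by Claim \ref{few}, then $U$-almost all $Z$ satisfy both $D(Z)\restr Y\in A_Y$ and $D(Z)\restr X\in A_X$. Therefore $S_X\in U$.

For $Z\in S_{X^*}$, let $b_Z$ be the unique member of $B$ that agrees with $D(Z)$ on $X^*$. By uniqueness, $D(Z)$ and $b_Z$ agree on $X$ whenever $Z\in S_X$. Suppose that $D(Z)\neq b_Z\restr Z$ for almost all $Z$. In $W$, choose for each such $Z$ a point $h(Z)\in Z$ where they disagree. There is $X\supseteq X^*$ such that $h(Z)\in X$ for almost all $Z$, and this contradicts $S_X\in U$.

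So the set $\{Z\in S_{X^*};\ D(Z)=b_Z\restr Z\}$ belongs to $U$, and hence is stationary in $W$. Since $|B|<\nu$, the map $Z\mapsto b_Z$ is constant on a stationary subset of it. The constant value is an ineffable branch for $D$.
\end{proof}

Before turning to the global results, we note that the theorem applies to the model that Magidor used for stationary reflection at $\aleph_{\omega+1}$.

\begin{coroll}
Let $\kappa_0=\omega$ and let $\kappa_1<\kappa_2<\cdots$ be supercompact. The full support iteration of the L\'evy collapses $\Coll(\kappa_n,<\kappa_{n+1})$ forces the super tree property at $\aleph_{\omega+1}$.
\end{coroll}

\begin{proof}
Let $W$ be the extension, let $n\geq1$, and let $\theta$ be large. By the lifting argument of \cite{Mag82}, a $\theta$-supercompactness embedding with critical point $\kappa_{n+1}$ lifts to $W$ after a forcing that is $\kappa_n$-closed in $W$. Apply Lemma \ref{seed} and Theorem \ref{criterion}, with $\bK$ trivial.
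\end{proof}

\section{The Forcing Construction}\label{sec:forcing}

Let $V$ have a proper class of supercompact cardinals. We may assume GCH, since the usual iteration forcing it preserves supercompactness \cite{Menas}. Cutting off the universe if necessary, we may also assume that no inaccessible cardinal is a limit of supercompact cardinals.

Let $\kappa_0=\omega$ and $\kappa_1=\omega_1$, and let $\kappa_{\gamma+2}$ be the least supercompact cardinal above $\kappa_{\gamma+1}$. For limit $\delta$, let $\kappa_\delta=\sup_{\gamma<\delta}\kappa_\gamma$ and $\kappa_{\delta+1}=\kappa_\delta^+$. We call these $\kappa_\delta$ the \emph{limit points}; they are all singular. Let $R$ be the class of the remaining $\kappa_\gamma$. For $\rho\in R$, let $\rho'$ be the next member of $R$. The forcing will turn $\kappa_\gamma$ into $\aleph_\gamma$.

The construction depends on a function $r$ that assigns to each uncountable $\rho\in R$ a member $r(\rho)\leq\rho$ of $R$. While making $\rho'$ the successor of $\rho$, we will add $\rho'$ many subsets of $r(\rho)$. Define a continuous sequence by $\mu_0=\omega$ and $\mu_{i+1}=\kappa_{\mu_i+\mu_i}$. We use the following three functions, where $\sigma$ ranges over $R$ and $\nu$ over the limit points:
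\[
\begin{array}{ll}
r_A(\sigma')=\sigma',&r_A(\nu^+)=\nu^+;\\[4pt]
r_B(\sigma')=\sigma,&r_B(\nu^+)=\nu^+;\\[4pt]
r_C(\sigma')=\sigma,&r_C(\nu^+)=
\begin{cases}\mu_i^+&\text{if }\mu_i<\nu\leq\mu_{i+1},\\
\nu^+&\text{if }\nu=\mu_i\text{ for a limit }i.\end{cases}
\end{array}
\]
If $\nu=\kappa_\delta$ is a limit point in $(\mu_i,\mu_{i+1}]$, then $\delta\leq\mu_i+\mu_i<\nu$, so $\cf(\nu)\leq\mu_i$. If $i$ is a limit, then $\mu_i=\kappa_{\mu_i}$. Thus the $\mu_i$ with $i$ limit are exactly the fixed points of $\gamma\mapsto\kappa_\gamma$. Note also that $r_C(\pi)\geq\mu_i^+$ whenever $\pi>\mu_i^+$. It follows that each of the three functions has the following properties.
\begin{enumerate}
\item[(R1)] For each uncountable $\rho\in R$, the class $\{r(\pi);\ \pi\geq\rho\}$ has at most two members below $\rho$.
\item[(R2)] For unboundedly many $\rho$ it has none. We call such a $\rho$ a \emph{cut point}.
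\item[(R3)] For each limit point $\nu$ there is $\rho<\nu$ such that $r(\pi)>\cf(\nu)$ for all $\pi\geq\rho$.
\end{enumerate}

Fix one of these functions $r$. A \emph{block} is an interval $[\rho,\rho')$ with $\rho\in R$ uncountable, and a \emph{coordinate} is a member of a block. Let $\ell$ agree on each block $[\rho,\rho')$ with a function given by Lemma \ref{laver} for $\rho'$. (We may assume global choice in order to pick these.) Each coordinate $\xi\in[\rho,\rho')$ has a \emph{type} and a \emph{stage} $s(\xi)\leq\xi$, defined along with the forcing.

\begin{definition}
We define $\bP_\zeta$ for coordinates $\zeta$ by recursion, and let $\bP_\omega$ be trivial. Let $\xi$ lie in the block $[\rho,\rho')$.
\begin{enumerate}
\item If $\xi$ is a limit ordinal, its type is $\rho$, its stage is $\xi$, and $\dot\bQ_\xi$ is a $\bP_\xi$-name for $\Coll(\rho,\ell(\xi))$.
\item If $\xi$ is a successor ordinal, its type and its stage are both $r(\rho)$, and $\dot\bQ_\xi$ is a $\bP_{r(\rho)}$-name for $\Add(r(\rho),1)$.
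\end{enumerate}
A condition in $\bP_\zeta$ is a function $p$ on a set of coordinates below $\zeta$ such that each $p(\xi)$ is a $\bP_{s(\xi)}$-name for a member of $\dot\bQ_\xi$, and such that, for every $\pi\in R$, fewer than $\pi$ members of $\dom(p)$ have type $\pi$. Outside $\dom(p)$ we read $p(\xi)$ as the empty function. We let $p\leq q$ when
\[
p\restr s(\xi)\force p(\xi)\supseteq q(\xi)\quad\text{for every coordinate }\xi<\zeta.
\]
The class forcing $\bP$ is the union of the $\bP_\zeta$.
\end{definition}

We only use names that have least rank among the names forced to be equal to them. Then for each block $[\rho,\rho')$ we have $\bP_\zeta\in V_{\rho'}$ for $\zeta<\rho'$, and $\bP_{\rho'}$ is the union of these forcings. For a limit point $\nu$ we have $|\bP_{\nu^+}|\leq2^\nu=\nu^+$. If two conditions agree on their common domain, their union is their greatest lower bound.

We write $G_\zeta$ for the generic filter on $\bP_\zeta$. A \emph{Cohen product} is a finite product of forcings
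\[
\bA(\sigma,J)=\Add(\sigma,J)^{V[G_\sigma]}\qquad(\sigma\in R,\ J\in V).
\]
The cardinals $\sigma$ that occur are its \emph{types}. Factors of the same type can be merged.

Let $\eta<\zeta$ be coordinates. As usual, $V[G_\zeta]$ is an extension of $V[G_\eta]$ by the \emph{tail} $\bR$. This consists of the conditions with domain included in $[\eta,\zeta)$, where $p\leq q$ in $\bR$ if $g\cup p\leq g\cup q$ for some $g\in G_\eta$. Call a coordinate $\xi\in[\eta,\zeta)$ \emph{low} if $s(\xi)<\eta$, and \emph{high} otherwise. The \emph{low part} $\bA$ and the \emph{high part} $\bT$ of $\bR$ consist of the conditions that use only low, respectively only high, coordinates. If $\eta\in[\rho,\rho')$, all high coordinates have type at least $\rho$. If $\eta=\rho$, the low coordinates are exactly those of type less than $\rho$.

\begin{lemma}[Factor Lemma]\label{factor}
Let $\eta<\zeta$ be coordinates with $\eta\in[\rho,\rho')$. Assume that $\bP_\xi$ has the $\pi$-covering property for all coordinates $\xi<\zeta$ and all $\pi\in R$. Then the following hold in $V[G_\eta]$.
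\begin{enumerate}
\item $\bA$ is equivalent to a Cohen product whose types are those of the low coordinates.
\item $\bT$ is $\rho$-directed closed.
\item The map $(a,t)\mapsto a\cup t$ is a projection from $\bA\times\bT$ to $\bR$. Its quotient over $V[G_\zeta]$ is equivalent to the suborder $\bS=\bT\cap G_\zeta$ of $\bT$.
\item If $\chi\leq\rho$ and $\bR$ adds no sequences of length less than $\chi$, then $\bS$ is $\chi$-closed in $V[G_\zeta]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The low coordinates are successor ordinals, and by (R1) they have finitely many types. Let $J_\sigma$ be the set of those of type $\sigma$. Evaluating names gives a map from $\bA$ to $\prod_\sigma\bA(\sigma,J_\sigma)$ that preserves and reflects the order. It is onto because $\bP_\sigma$ has the $\sigma$-covering property.

(2) Let $D\subseteq\bT$ be directed and of size less than $\rho$. Cover it by a set $D'\subseteq\bT$ in $V$ of size less than $\rho$. Take a name $\dot D$, and $g\in G_\eta$ forcing that $\dot D$ is a directed subset of $D'$. We define a condition $t^*$ with domain $\bigcup_{t\in D'}\dom(t)$, which is allowed because high coordinates have type at least $\rho$. Since $s(\xi)\geq\eta$ for $\xi$ in this set, we can let $t^*(\xi)$ be a $\bP_{s(\xi)}$-name for $\bigcup_{t\in\dot D}t(\xi)$ if this union is in $\dot\bQ_\xi$, and for $\emptyset$ otherwise.

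We check that $g'\cup t^*\leq g'\cup t$ whenever $g'\leq g$ forces $t\in\dot D$, by induction on the coordinate $\xi$. Take a generic filter on $\bP_{s(\xi)}$ containing $(g\cup t^*)\restr s(\xi)$. By the induction hypothesis it contains $t\restr s(\xi)$ for every $t$ in the interpretation of $\dot D$. Hence the values of the names $t(\xi)$ form a directed family of size less than $\rho$. The type of $\xi$ is still regular in this extension, so their union is a condition and equals the value of $t^*(\xi)$.

(3) The map preserves the order. Suppose that $a_1\cup t_1\leq a\cup t$, as witnessed by $g\in G_\eta$. Then $a_1\leq a$. Let $t_2(\xi)$ name $t_1(\xi)$ if this includes $t(\xi)$, and $t(\xi)$ otherwise. Then $t_2\leq t$, and induction on the coordinates gives $g\cup a_1\cup t_2\leq g\cup a_1\cup t_1$. So the map is a projection. Its quotient is $(\bA\cap G_\zeta)\times\bS$, and the first factor is directed.

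(4) A decreasing sequence in $\bS$ of length less than $\chi$ lies in $V[G_\eta]$. Let $D$ be its range, and define $\dot D$ and $t^*$ as in (2). Take $p\in G_\zeta$ forcing $\dot D\subseteq\dot G_\zeta$. It suffices to show that $p\leq t^*$. If not, there are $\xi$, $t$ and $p_1\leq p\restr s(\xi)$ such that $p_1$ forces $t\in\dot D$ and $p(\xi)\not\supseteq t(\xi)$. Let $\dot y$ name a member of $\dot\bQ_\xi$ which $p_1$ forces to extend $p(\xi)$ and to be incompatible with $t(\xi)$. In $p$, replace $p\restr s(\xi)$ by $p_1$ and $p(\xi)$ by $\dot y$. We get an extension of $p$ that forces $t\in\dot D$ and is incompatible with $t$, a contradiction.
\end{proof}

The next lemma shows in particular that the hypothesis of Lemma \ref{factor} always holds.

\begin{lemma}[Preservation Lemma]\label{pres}
Let $\zeta$ be a coordinate and let $\rho\in R$ be uncountable.
\begin{enumerate}
\item $\bP_\zeta$ has the $\rho$-covering property.
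\item Suppose that $\rho\leq\zeta$. Let $\bK$ be a Cohen product with types less than $\rho$, let $\bB=\bA(\rho,J)$, and let $K\times B$ be generic over $V[G_\zeta]$. Then $\bK$ is $\rho$-c.c.\ in $V[G_\zeta][B]$. Moreover, every sequence of length less than $\rho$ in $V[G_\zeta][K\times B]$ lies in $V[G_\rho][A\times K]$, where $A$ is the part of $G_\zeta$ on the coordinates in $[\rho,\zeta)$ of type less than $\rho$.
\item A Cohen product with types in $[\rho,\zeta]$ adds no sequences of length less than $\rho$ to $V[G_\zeta]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Clause (3) follows from (2) by adding the factors in increasing order of type. We prove (1) and (2) by induction on $\zeta$. If $\rho>\zeta$, then $|\bP_\zeta|<\rho$ and there is nothing more to prove.

Let $\rho<\zeta$. By Lemma \ref{factor} with $\eta=\rho$, the model $V[G_\zeta][K\times B]$ is included in an extension of $V[G_\rho]$ by $(\bA\times\bK)\times(\bT\times\bB)$. In $V[G_\rho]$, the first factor is $\rho$-c.c.\ by the induction hypothesis, and the second is $\rho$-closed. Lemma \ref{easton} gives the statement about sequences. It also shows that $\bK$ is $\rho$-c.c.\ in $V[G_\rho][T\times B][A]$, and hence in the submodel $V[G_\zeta][B]$. Clause (1) follows because $\bP_\rho$ and $\bA$ both have the $\rho$-covering property.

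Finally let $\rho=\zeta$. By Lemma \ref{easton}, it is enough to prove (1) and to show that $\bK$ is $\rho$-c.c.\ in $V[G_\rho]$. If $\rho=\omega_1$, then $\bP_\rho$ is trivial and $\bK$ adds Cohen reals.

Suppose that $\rho$ is supercompact in $V$. As in Lemma \ref{factor}(1), we can present $\bP_\rho*\dot\bK$ by adding further coordinates to $\bP_\rho$. Its conditions are then functions of size less than $\rho$, with fewer than $\rho$ possible values at each coordinate. Two of them are compatible if they agree on their common domain. By the $\Delta$-system lemma, $\bP_\rho*\dot\bK$ is $\rho$-c.c.

Suppose that $\rho=\nu^+$ for a limit point $\nu$. We have already proved (1) and (2) for this $\zeta$ and all uncountable $\pi\in R\cap\nu$. Taking $\pi$ above the types of $\bK$ gives the chain condition. If $\nu^+$ became singular, its cofinality would be less than some such $\pi$, contrary to the $\pi$-covering property. So $\nu^+$ stays regular. Since $|\bP_\rho|\leq\nu^+$, the range of a sequence of length at most $\nu$ is covered by a set in $V$ enumerated in type $\nu^+$, and hence by a proper initial segment of that set.
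\end{proof}

Let $G$ be generic for $\bP$. Above a cut point $\rho$ there are no low coordinates, so the rest of the forcing is $\rho$-closed. By (R2) and the standard theory of such class iterations, $V[G]$ satisfies ZFC and is the union of the models $V[G_\zeta]$. The members of $R$ remain regular, and each ordinal in a block $[\rho,\rho')$ gets cardinality $\rho$. Hence
\[
\aleph_\gamma^{V[G]}=\kappa_\gamma\quad\text{for every }\gamma.
\]
In $V[G]$, the infinite regular cardinals are the members of $R$, and the singular cardinals are the limit points.

We now lift embeddings. Let $j:V\to M$ have critical point $\kappa$, with ${}^\kappa M\subseteq M$, and let $\bB$ be a Cohen product with types less than $\kappa$. A lifting of $j$ sends each factor $\bA(\sigma,J)$ to $\bA(\sigma,j(J))$, and acts on its conditions by moving the indices along $j$. Therefore
\begin{equation}\label{cohen}
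j(\bB)\cong\bB\times\bB^\dagger,\qquad j(b)\mapsto(b,\emptyset),
\end{equation}
where $\bB^\dagger$ is the Cohen product with factors $\bA(\sigma,j(J)\setminus j[J])$.

\begin{lemma}[Lifting Lemma]\label{lift}
Let $\chi\leq\rho$ be uncountable members of $R$ and let $\kappa=\rho'$. Let $\zeta>\kappa$ be a coordinate such that all coordinates in $[\kappa,\zeta)$ have type at least $\chi$, and put $W=V[G_\zeta]$. Let $\theta$ be inaccessible with $\bP_\zeta\in V_\theta$, and let $j:V\to M$ be given by Lemma \ref{laver} for $\kappa$ and $\theta$. Then there are $\bK,\bE\in W$ such that
\begin{enumerate}
\item $\bK$ is a Cohen product with types in $\{r(\rho)\}\cup[\chi,\rho]$, and $\bE$ is $\chi$-closed in $W$;
\item $\bK\times\bE$ has the $\rho$-covering property over $W$;
\item in every extension of $W$ by $\bK\times\bE$, the embedding $j$ lifts to $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
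Let $N=V[G_\kappa]$. Let $\bB$ and $\bT$ be the low and high parts of the tail from $\kappa$ to $\zeta$, and let $\bS$ be the quotient. Forcing with $\bS$ over $W$ gives a model $N[B\times T]$. In $N$, the forcing $\bT$ is $\kappa$-directed closed, and $\bB$ is a $\kappa$-c.c.\ Cohen product with types in $[\chi,\rho]$. By Lemmas \ref{easton} and \ref{pres}(3),
\begin{equation}\label{short}
N[B\times T]\text{ has the same sequences of length less than }\chi\text{ as }N.
\end{equation}
In particular $\bS$ is $\chi$-closed in $W$.

The last block of $j(\bP_\kappa)$ is $[\rho,j(\kappa))$. Its initial segment up to $\kappa$ is $\bP_\kappa$, and at coordinate $\kappa$ it forces with $\bC=\Coll(\rho,\theta)^N$. By Lemma \ref{absorb}, applied in $M[G_\kappa]$, forcing with $\bC$ over $N[T]$ gives a model $N[C]$, where $C$ is $\bC$-generic over $N$ and $T\in M[G_\kappa][C]$. Put $M_1=M[G_\kappa][C]$. This model is closed under $\theta$-sequences in $N[C]$.

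In $M_1$, let $\bR_1$ be the tail of $j(\bP_\kappa)$ from $\kappa+1$ to $j(\kappa)$. By Lemma \ref{factor} in $M$, its low part $\bA_1$ is a Cohen product of type $r(\rho)$, and its high part $\bT_1$ is $\rho$-closed.

Let $\dot\bT^*$ be the $\bR_1$-name for the high part of the tail of $j(\bP_\zeta)$ from $j(\kappa)$ to $j(\zeta)$. It is forced to be $j(\kappa)$-directed closed. Since $j\restr\bP_\zeta\in M$, we have $j[T]\in M_1$. This set has size less than $\theta$, and it is forced to be directed in $\dot\bT^*$ because $j$ fixes the members of $G_\kappa$. In $M_1$, choose a name $\dot m$ for a lower bound of $j[T]$, and let $\bT_2$ be the term forcing for $\dot\bT^*$ below $\dot m$. Both $\bT_1$ and $\bT_2$ are $\rho$-closed in $M_1$, and hence in $N[C]$.

It follows that $\bQ=\bC*(\dot\bT_1\times\dot\bT_2)$ is $\rho$-closed in $N[T]$. By \eqref{short} it is $\chi$-closed in $N[B\times T]$. So (1) holds for
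\[
\bE=\bS*\dot\bQ,\qquad\bK=\bA_1\times\bB^\dagger.
\]
By the product lemma, an extension of $W$ by $\bK\times\bE$ has the form
\[
N[C][T_1\times T_2\times A_1\times B\times B^\dagger],
\]
where the five filters are mutually generic over $N[C]$.

This is an extension of $N$ by the product of a $\rho$-closed forcing with a Cohen product whose types are at most $\rho$. Force first with the Cohen factor of type $\rho$. By Lemma \ref{pres}, this adds no sequences of length less than $\rho$, so the closed forcing stays $\rho$-closed, and the rest of the Cohen product is $\rho$-c.c.\ afterwards. Now Lemma \ref{easton} gives (2).

For (3), the filter $A_1\times T_1$ projects to a generic filter on $\bR_1$. Together with $G_\kappa$ and $C$ it gives a $j(\bP_\kappa)$-generic filter $G^*$, and $j$ lifts to $j:N\to M[G^*]$. The interpretation of $\dot\bT^*$ is $j(\bT)$. By Lemma \ref{term}, $T_2$ gives a filter $T^*\subseteq j(\bT)$, generic over $M[G^*]$, which includes $j[T]$. By \eqref{cohen}, $B\times B^\dagger$ gives a filter on $j(\bB)$, generic over $M[G^*][T^*]$, which includes $j[B]$. So $j$ lifts to $N[B\times T]$. In particular $j(G_\zeta)$ is generic over $M$ and includes $j[G_\zeta]$, so $j$ lifts to $W$.
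\end{proof}

\section{The Tree Properties in the Final Models}

Since $V[G]$ satisfies the power set axiom, for given $\kappa$ and $\lambda$ all the $(\kappa,\lambda)$-trees, level sequences and subsets of $[\lambda]^{<\kappa}$ of $V[G]$ lie in a single $V[G_\zeta]$. So $\kappa$ has the super tree property in $V[G]$ provided that it has it in $V[G_\zeta]$ for all large $\zeta$.

\begin{proposition}\label{singular}
For each of the three functions $r$ and every limit point $\nu$, the cardinal $\nu^+$ has the super tree property in $V[G]$.
\end{proposition}

\begin{proof}
Let $W=V[G_\zeta]$ with $\zeta>\nu^+$, and let $\lambda\geq\nu^+$. Let $\chi$ be the least member of $R$ above $\cf^V(\nu)$. Then $\cf^W(\nu)<\chi<\nu$. By (R3), for every large enough $\rho\in R\cap\nu$, all coordinates from $\rho$ on have type at least $\chi$.

Fix such a $\rho$ and apply Lemma \ref{lift} with $\theta>\lambda$. The types of $\bK$ lie in $[\chi,\rho]$. By Lemma \ref{pres}, $\bK$ is $\rho'$-c.c.\ in $W$ and adds no sequences of length less than $\chi$. Hence $\bK\times\bE$ is admissible. It has the $\rho$-covering property, and it adds a $\rho$-measure by Lemma \ref{seed}. Theorem \ref{criterion} gives $(\nu^+,\lambda)$-ITP in $W$.
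\end{proof}

For successors of regular cardinals we argue as in \cite{CF,Font13,Unger14}. The additional forcing $\bA^*$ is needed only for Theorem C.

\begin{proposition}\label{regular}
Let $\rho\in R$ be uncountable with $r(\rho)<\rho$, and let $\kappa=\rho'$. Let $\zeta>\kappa$ be a coordinate such that all coordinates in $[\kappa,\zeta)$ have type at least $\rho$. Let $A^*$ be generic over $V[G_\zeta]$ for a possibly trivial Cohen product $\bA^*$ with types less than $\rho$. Then $\kappa$ has the super tree property in $V[G_\zeta][A^*]$.
\end{proposition}

\begin{proof}
Let $W=V[G_\zeta]$. In $W[A^*]$, let $D$ be a level sequence of a $(\kappa,\lambda)$-tree $F$. Apply Lemma \ref{lift} with $\chi=\rho$ and $\theta>\lambda$, and then apply \eqref{cohen} to $\bA^*$. Grouping the Cohen factors by type, we find that $j$ lifts to $W[A^*]$ in an extension
\[
W[A^*][K\times B\times E].
\]
Here $\bK$ is a Cohen product with types less than $\rho$, the forcing $\bB$ is a Cohen product of type $\rho$, and $\bE$ is $\rho$-closed in $W$.

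Let $d=j(D)(j[\lambda])$, and define $b(\xi)=d(j(\xi))$ for $\xi<\lambda$. For $X\in[\lambda]^{<\kappa}$ in $W[A^*]$ we have $j(X)=j[X]$ and $j(\lev_X)=j[\lev_X]$. So $d\restr j(X)=j(f)$ for some $f\in\lev_X$, and then $f=b\restr X$. Thus $b$ is a cofinal branch of $F$.

By Lemma \ref{pres}, in $W[B]$ the forcing $\bA^*\times\bK$ is $\rho$-c.c.\ and $\bE$ is still $\rho$-closed. Also $\bB$ is $\kappa$-c.c.\ in $W$, so every subset of $\lambda$ of size less than $\kappa$ in $W[B]$ is included in one from $W$. The block $[\rho,\kappa)$ ensures that $2^{r(\rho)}\geq\kappa$ in $W[B]$. We can therefore apply Lemma \ref{ccclosed} over $W[B]$, taking for the sets $L_X$ suitable restrictions of the levels of $F$. It gives $b\in W[A^*][K\times B]$.

By Lemma \ref{pres} again, $\bA^*\times(\bK\times\bB)^2$ is $\kappa$-c.c.\ in $W$, so $(\bK\times\bB)^2$ is $\kappa$-c.c.\ in $W[A^*]$. Lemma \ref{square} gives $b\in W[A^*]$.

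Finally, $j(b)\restr j[\lambda]=d$, so $j[\lambda]\in j(\{X;\ b\restr X=D(X)\})$. For every club $C\in W[A^*]$ we have $j[\lambda]=\bigcup j[C]\in j(C)$, as in the proof of Lemma \ref{seed}. Hence $b$ is ineffable for $D$.
\end{proof}

\begin{lemma}\label{arith}
If $\nu$ is a limit point and $r(\nu^+)=\nu^+$, then in $V[G]$ the cardinal $\nu$ is a strong limit and $2^\nu=\nu^+$.
\end{lemma}

\begin{proof}
For each of the three functions, the hypothesis implies that for every $\rho<\nu$ the coordinates of type less than $\rho$ are bounded below $\nu$. By Lemma \ref{pres}(2), for each uncountable $\rho\in R\cap\nu$ there is $\zeta<\nu$ such that all sequences of length less than $\rho$ in $V[G]$ lie in $V[G_\zeta]$. Since $|\bP_\zeta|<\nu$ and GCH holds in $V$, it follows that $\nu$ is a strong limit and that $2^\nu=\nu^{\cf(\nu)}=\nu^+$ in $V[G]$.
\end{proof}

In each of the following three proofs, Proposition \ref{singular} takes care of the successors of singular cardinals. The other regular cardinals above $\aleph_1$ in $V[G]$ are those of the form $\kappa=\rho'$ with $\rho\in R$ uncountable.

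\begin{proof}[Proof of Theorem A]
Take $r=r_A$. It remains to check GCH. At singular cardinals it holds by Lemma \ref{arith}. If $\sigma\in R$, then $\sigma'$ is a cut point, so all subsets of $\sigma$ lie in $V[G_{\sigma'}]$. The forcing $\bP_{\sigma'}$ is trivial if $\sigma=\omega$. Otherwise it is $\sigma'$-c.c.\ of size $\sigma'$, with $\sigma'$ inaccessible in $V$. In both cases $2^\sigma=\sigma'$ in $V[G]$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Take $r=r_B$. Lemma \ref{arith} gives the cardinal arithmetic. Suppose that $\kappa=\rho'$ and that $\rho$ is not the successor of a limit point. Then $r(\rho)<\rho$, and all coordinates from $\kappa$ on have type at least $\rho$. So Proposition \ref{regular}, with $\bA^*$ trivial, applies to every coordinate $\zeta>\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem C]
Take $r=r_C$. Suppose that $\kappa=\rho'$ and that in $V[G]$ the cardinal $\rho$ is not the successor of a fixed point of the aleph function. Then $r(\rho)<\rho$. Let $i$ be such that $\mu_i<\kappa<\mu_{i+1}$, so that $\mu_i^+\leq\rho$. If $\mu_i^+=\rho$, then all coordinates from $\kappa$ on have type at least $\rho$, and we conclude as for Theorem B.

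Suppose that $\mu_i^+<\rho$. Consider in $V[G]$ a tree of height $\kappa$ with levels of size less than $\kappa$, coded by a subset of $\kappa$. By Lemma \ref{pres}(2), applied to $\kappa'$, it lies in the extension of $V[G_{\kappa'}]$ by the coordinates from $\kappa'$ on that have type at most $\kappa$. Those of them that are not in the block $[\kappa',\kappa'')$ form a set $J$ of coordinates of type $\mu_i^+$. Hence the tree lies in $V[G_{\kappa''}][A^*]$, where $A^*$ is the part of $G$ on $J$. By Lemma \ref{factor}, $A^*$ is generic over $V[G_{\kappa''}]$ for $\bA(\mu_i^+,J)$.

All coordinates in $[\kappa,\kappa'')$ have type at least $\rho$. By Proposition \ref{regular}, $\kappa$ has the super tree property, and so the tree property, in $V[G_{\kappa''}][A^*]$. Thus our tree has a branch of length $\kappa$.
\end{proof}

\section{Conclusions}

The super tree property can hold at the successors of all singular cardinals simultaneously. In each of our three models, the tree property really fails at the regular cardinals above $\aleph_1$ that we left out, by Specker's theorem and the cardinal arithmetic computed above.

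We have not settled Magidor's question. The exceptions in Theorem C are double successors of singular strong limit cardinals, and removing them requires failures of the Singular Cardinals Hypothesis. For the strong and super tree properties this may be a real obstruction, since it is open whether that hypothesis can fail above a cardinal with either property \cite{LH,AdkNote}. We also do not know whether the tree property in Theorem C can be replaced throughout by the strong tree property.

\begin{thebibliography}{99}

\bibitem{Abraham} U. Abraham, \emph{Aronszajn trees on $\aleph_2$ and $\aleph_3$}, Ann. Pure Appl. Logic 24 (1983).

\bibitem{Adk24} W. Adkisson, \emph{The strong and super tree properties at successors of singular cardinals}, J. Symb. Log. 89 (2024).

\bibitem{Adk25} W. Adkisson, \emph{Tree properties at successors of singulars of many cofinalities}, arXiv:2502.01762 (2025).

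\bibitem{Adk26} W. Adkisson, \emph{Strong tree properties along many segments of successors of singulars}, arXiv:2608.07689 (2026).

\bibitem{AdkNote} W. Adkisson, \emph{A note on narrow systems}, arXiv:2610.00934 (2026).

\bibitem{Cummings} J. Cummings, \emph{Iterated forcing and elementary embeddings}, in: Handbook of Set Theory, Springer, 2010.

\bibitem{CF} J. Cummings and M. Foreman, \emph{The tree property}, Adv. Math. 133 (1998).

\bibitem{Six} J. Cummings, Y. Hayut, M. Magidor, I. Neeman, D. Sinapova and S. Unger, \emph{The tree property on long intervals of regular cardinals}, arXiv:2505.08118 (2025).

\bibitem{Font13} L. Fontanella, \emph{Strong tree properties for small cardinals}, J. Symb. Log. 78 (2013).

\bibitem{Font14} L. Fontanella, \emph{The strong tree property at successors of singular cardinals}, J. Symb. Log. 79 (2014); arXiv:1209.1814.

\bibitem{GH} M. Golshani and Y. Hayut, \emph{The tree property on a countable segment of successors of singular cardinals}, Fund. Math. 240 (2018).

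\bibitem{HS} S. Hachtman and D. Sinapova, \emph{The super tree property at the successor of a singular}, Israel J. Math. 236 (2020).

\bibitem{Jech} T. Jech, \emph{Some combinatorial problems concerning uncountable cardinals}, Ann. Math. Logic 5 (1972/73).

\bibitem{LH} C. Lambie-Hanson, \emph{Narrow systems revisited}, Bull. Lond. Math. Soc. 56 (2024).

\bibitem{Mag74} M. Magidor, \emph{Combinatorial characterization of supercompact cardinals}, Proc. Amer. Math. Soc. 42 (1974).

\bibitem{Mag82} M. Magidor, \emph{Reflecting stationary sets}, J. Symb. Log. 47 (1982).

\bibitem{MS} M. Magidor and S. Shelah, \emph{The tree property at successors of singular cardinals}, Arch. Math. Logic 35 (1996).

\bibitem{Menas} T. K. Menas, \emph{Consistency results concerning supercompactness}, Trans. Amer. Math. Soc. 223 (1976).

\bibitem{Mitchell} W. Mitchell, \emph{Aronszajn trees and the independence of the transfer property}, Ann. Math. Logic 5 (1972/73).

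\bibitem{Neeman} I. Neeman, \emph{The tree property up to $\aleph_{\omega+1}$}, J. Symb. Log. 79 (2014).

\bibitem{Sinapova} D. Sinapova, \emph{The tree property at $\aleph_{\omega+1}$}, J. Symb. Log. 77 (2012).

\bibitem{Specker} E. Specker, \emph{Sur un probl\`eme de Sikorski}, Colloq. Math. 2 (1949).

\bibitem{Unger12} S. Unger, \emph{Fragility and indestructibility of the tree property}, Arch. Math. Logic 51 (2012).

\bibitem{Unger13} S. Unger, \emph{Aronszajn trees and the successors of a singular cardinal}, Arch. Math. Logic 52 (2013).

\bibitem{Unger14} S. Unger, \emph{A model of Cummings and Foreman revisited}, Ann. Pure Appl. Logic 165 (2014).

\bibitem{Unger16} S. Unger, \emph{The tree property below $\aleph_{\omega\cdot2}$}, Ann. Pure Appl. Logic 167 (2016).

\bibitem{Weiss} C. Wei\ss, \emph{The combinatorial essence of supercompactness}, Ann. Pure Appl. Logic 163 (2012).

\end{thebibliography}

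\end{document}
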